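\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=22truemm]{geometry}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{prop}[Thm]{Proposition}
\newtheorem{lem}[Thm]{Lemma}
\newtheorem*{MQues}{Main Question}
\theoremstyle{remark}
\newtheorem{ex}[Thm]{Example}
\theoremstyle{definition}
\newtheorem{defn}[Thm]{Definition}
\newtheorem{Setup}{Setup}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\P{\mathbb{P}}
\def\K{\mathbb{K}}
\def\LL{\mathbb{L}}
\def\SS{\mathbb{S}}
\def\BB{\mathbb{B}}
\def\O{\mathcal{O}}
\def\X{\mathcal{X}}
\def\HH{\mathcal{H}}
\def\B{\mathcal{B}}
\def\NN{\mathcal{N}}
\def\Re{\operatorname{Re}}
\def\ss{\mathrm{ss}}

\begin{document}

\title{Bubbling of K\"ahler-Einstein threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all bubbles of a non-collapsing algebraic family of
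K\"ahler-Einstein threefolds with Gorenstein central fiber, along any section.
They exist as pointed Gromov-Hausdorff limits without passing to subsequences.
A finite algorithm computes their underlying varieties and their scales from
the germ of the family, and the scales are monomials in $|t|$ and its iterated
logarithms. This proves, for such families, the algebraicity of bubbles
conjectured by Sun and by de Borbon-Spotti. The tangent cones may have singular
links and the singularities may be strictly K-semistable. In that case the
periods of the transverse ADE singularities enter the second step of the
construction.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}

This paper identifies the bubbles of degenerating K\"ahler-Einstein metrics
with algebraically constructed varieties in complex dimension three, following
the program of \cite{DS2, Sun, dBS, Od}. We work over $\C$, in the following
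situation.

\begin{Setup}\label{Setup}
Let $\pi\colon\X\to\Delta\ni0$ be a flat polarized family of projective
threefolds over a smooth algebraic curve, with a uniformizer $t$ at $0$ and a
section $\sigma$. The fiber $\X_0$ is Gorenstein and log terminal. For $t\ne0$,
the fiber $\X_t$ is smooth and has a K\"ahler-Einstein metric $\omega_t$ in the
class of the polarization. In the Ricci-flat case, $K_{\X_t}$ is trivial. We
assume that the family is \emph{non-collapsing}: as $t\to0$, the spaces
$(\X_t,\omega_t)$ converge to a singular K\"ahler-Einstein metric on $\X_0$ in
the Gromov-Hausdorff sense, compatibly with the topology of $\X$. For families of
Calabi-Yau varieties this is automatic \cite{RZ, DS1}.
\end{Setup}

\begin{MQues}[see \cite{Sun, dBS, Od}]
What are the pointed limits of $(\X_{t_j},r_j^{-2}\omega_{t_j},\sigma(t_j))$ for
$t_j\to0$ and $r_j\to0$? Can they be computed from the germ of the family?
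\end{MQues}

These limits are called \emph{bubbles}. Donaldson-Sun \cite{DS2} showed that they
are affine varieties. They also obtained the tangent cone $C$ of a singularity in
two steps, through a K-semistable cone $W$. Sun \cite{Sun} proved that a
subsequence of any given sequence $t_j$ has finitely many bubbles up to scaling.
He conjectured that the first non-conical one, the \emph{minimal bubble}, also
has a two-step algebraic construction \cite[Conjecture 5.4]{Sun}.
De Borbon-Spotti \cite{dBS} conjectured that iterating such a construction gives
all the bubbles. Odaka \cite{Od} constructed candidates $\X'_{\min,0}$ and
$\X''_{\min,0}$, which are negative weight deformations of $W$ and $C$. The
second depends on the choice of a test configuration from $W$ to $C$, and he
asked whether some choice gives the metric bubble.

We answer these questions in Setup \ref{Setup}. Put $\ell_1=-\log|t|$ and
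$\ell_{k+1}=\log\ell_k$.

\begin{Thm}\label{main}
There are finitely many scales $1=r_0\gg r_1\gg\dots\gg r_m$, each of the form
\[
|t|^{a_0}\ell_1^{a_1}\cdots\ell_k^{a_k}\qquad(a_i\in\R),
\]
pointed affine threefolds $(Z_1,0),\dots,(Z_m,0)$, and Calabi-Yau cones
$C_0,\dots,C_m=\C^3$ of strictly increasing volume densities, with the following
properties.
\begin{enumerate}
\item\label{m1} For $1\le i\le m$, the spaces $(\X_t,r_i^{-2}\omega_t,\sigma(t))$
converge as $t\to0$ to a complete weak Ricci-flat K\"ahler metric on $(Z_i,0)$.
Its tangent cone is $C_{i-1}$ at infinity and $C_i$ at $0$.
\item\label{m2} At all scales $r$ with $r_{i+1}\ll r\ll r_i$, the limit is $C_i$.
Here $r_{m+1}=0$. So there are no other bubbles, up to scaling.
\item\label{m3} The algorithm of \S\ref{sec:alg} computes the scales, the pointed
varieties and the cones from the \'etale germ of $(\X,t,\sigma)$ at $\sigma(0)$.
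\item\label{m4} If $m\ge1$, then $Z_1$ is the central fiber of a test
configuration of Odaka's $\X'_{\min,0}$, formed in suitable coordinates. It is
induced by a test configuration from $W$ to $C=C_0$.
\end{enumerate}
\end{Thm}

Iterated logarithms already occur for quintics.

\begin{ex}[see \S\ref{sec:ex}]\label{quintic}
Let $Q$ be a general quintic form, and consider the quintic threefolds with
affine equation
\[
xy=z^2w^2+z^4+tw^3+t^3z+Q(x,y,z,w),\qquad\sigma(t)=0.
\]
Their Calabi-Yau metrics have exactly two non-conical bubbles along $\sigma$:
\begin{align*}
Z_1&=\{xy=z^2w^2+w^3\},&r_1&=|t|^{2/3}\,\ell_1^{1/2},\\
Z_2&=\{xy=w^3+z\}\simeq\C^3,&r_2&=|t|^{2/3}\,\ell_2^{-2/15}.
\end{align*}
Here $\X'_{\min,0}=\{xy=z^2w^2+z^4+w^3+z\}$ is smooth at the base point, but
$Z_1$ is singular there. So the equality of the local volumes of $\X'_{\min,0}$
and $\X''_{\min,0}$ asserted in \cite{Od} fails for the test configuration
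selected by the metric. Since $r_1/r_2$ grows more slowly than any power of
$1/|t|$, rescaling by powers of $t$ cannot separate the two bubbles.
\end{ex}

The identification of bubbles was known for the explicit models in
\cite{dBS, Od} and for polarized K3 surfaces \cite{Ta}. In those cases $W=C$.
When $W\ne C$, the coordinates in which the metric looks conical drift to
infinity in $\operatorname{Aut}(C)$ as the scale decreases. To find the bubble,
one needs this drift up to a bounded error. We prove that it is a gradient flow
up to a summable error. The function driving it has a quadratic part, from the
locally trivial deformations of the link, and one term for each singular ray of
$C$. That term is the squared norm of the periods of the transverse ADE
deformation, and it is not quadratic in the deformation parameters.

Several ingredients come from earlier work. The critical weight in our algorithm
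is that of \cite{Sun, dBS, Od}. Comparing with model metrics and correcting by
automorphisms at each scale is the method of \cite{HS, Sz, ChS}; see also
\cite{SZ, Zh} for polynomial convergence to cones. The relation between periods
and the volume deficit of ALE spaces appears in \cite{BH}. Iterated logarithms in
gradient flows of this type were found by Haiden-Katzarkov-Kontsevich-Pandit
\cite{HKKP}; see also \cite{IN}.

We use dimension three in two ways: the links are orbifolds with singular
circles, and the drift takes place in a space of dimension at most two. Higher
dimensions and non-Gorenstein fibers are not treated. We also do not claim that
the limit \emph{metric} on $Z_i$ is determined by the germ alone.

\section{Minimal bubble}\label{sec:2}

\subsection{Review of the basics}\label{sec:rev}

By a \emph{limit space} we mean $\X_0$ or a bubble. We use the following known
facts.

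\begin{Thm}\label{review}
Let $Z$ be a limit space and $p\in Z$.
\begin{enumerate}
\item\label{R1} {\rm(\cite{DS1, DS2})} $Z$ is a normal log terminal variety.
The convergence to $Z$ is smooth on its regular part, with locally bounded
K\"ahler potentials. If $Z$ is non-compact, it is affine, and its regular
functions are the holomorphic functions of polynomial growth.
\item\label{R2} {\rm(\cite{DS2, LX, LWX})} The minimizer of the normalized volume
at $p$ has a K-semistable graded cone $W$. The metric tangent cone $C$ is the
unique K-polystable degeneration of $W$, and its Calabi-Yau cone metric is unique
up to automorphisms. If $p$ is Gorenstein, so is $C$ {\rm(see \cite[\S2.1]{Od})}.
\item\label{R3} {\rm(\cite[\S3.2]{DS2})} Lift each graded piece of $\O(W)$, of
degree $d$, to a subspace $E_d\subset\O_{Z,p}$. A non-zero element of $E_d$ has
size $e^{-ds+o(s)}$ on $B(p,e^{-s})$. Along a blow-up sequence, each homogeneous
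holomorphic function of degree $d$ on $C$ is a limit of elements of $E_d$. If
such functions embed $C$, then the initial forms of their approximations give
embeddings of $W$ converging to $C$ in the multigraded Hilbert scheme.
\item\label{R4} {\rm(\cite{XZ})} The normalized volumes of log terminal threefold
singularities accumulate only at $0$.
\item\label{R5} {\rm(\cite[Proposition 3.1]{LS})} If rescalings of
$(\X_{t_j},\omega_{t_j})$ converge to a cone with radius function $r$, then on
bounded balls they have K\"ahler potentials converging uniformly to $r^2$.
\item\label{R6} {\rm(\cite[\S5]{DS1})} The link of $C$ is a Sasaki-Einstein
orbifold.
\item\label{R7} {\rm(\cite[Theorem 2.14]{HS}, \cite[Lemma 3.1]{ChS})} A homogeneous
harmonic function on $C$ of degree in $[0,2]$ is the sum of the real part of a
holomorphic function and a Reeb invariant harmonic function of degree $2$. The
gradients of the latter functions, together with $r\partial_r$, span a real form
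of the Lie algebra of holomorphic vector fields commuting with $r\partial_r$.
The complex structure maps them to Killing fields.
\end{enumerate}
\end{Thm}

We normalize $dd^c$ so that $\omega_C=dd^cr^2$, and write $|\Omega|^2$ for the
volume form defined by a holomorphic top form $\Omega$.

\subsection{Construction as deformation of cone}

\subsubsection{The parameter space}

\begin{Setup}\label{Setup2}
Let $C\ne\C^3$ be a Gorenstein tangent cone, with $\omega_C^3=|\Omega|^2$, and put
$\xi=r\partial_r$. Let $G$ be its reductive group of automorphisms commuting with
$\xi$. Write $G^0=T\cdot G^{\ss}$, with $T$ the connected center and $G^{\ss}$
semisimple, and let $K\subset G^0$ be the subgroup of isometries. Let
$\mathfrak p\subset\sqrt{-1}\operatorname{Lie}K$ consist of the elements
preserving $\Omega$, and put $N_0=\mathfrak p\cap\operatorname{Lie}T$. Then
$\dim N_0\le2$. For $A\in\mathfrak p$, put $H_A=A(r^2)$. These are the invariant
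harmonic functions of Theorem \ref{review}\eqref{R7}. We give $\mathfrak p$ an
inner product proportional to $\int_{r=1}H_AH_B$. On $N_0$ it is proportional to
the Hessian of the volume function at $\xi$ \cite{MSY}, so it is determined by
the Hilbert series of $C$.

Embed $C\subset\C^n$ equivariantly for $G$, by linearly independent homogeneous
functions $z_1,\dots,z_n$. Let $f=(f_1,\dots,f_c)$ be homogeneous generators of
its ideal, forming a basis of a representation of $G$.
\end{Setup}

Consider tuples $h=(h_1,\dots,h_c)$ of polynomials without constant terms, and
put $X_h=V(f+h)$. The \emph{weight} of a term $z^a$ of $h_i$ is
$\deg z^a-\deg f_i$. We impose a large upper bound on the weights. Let
$\mathcal G$ be the algebraic group of operations of non-positive weight on such
equations. It consists of polynomial changes of coordinates fixing $0$, and
changes of generators, which do not raise degrees. In the space of tuples of
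non-positive weight, choose a $G$-invariant complement $\mathbb V$ to the tangent
space of $\mathcal G\cdot f$. Define the reduced $G$-varieties
\[
\HH=\{h\mid h_{\le0}\in\mathbb V,\ \dim_0X_h\ge3\},\qquad
\B=\{x\in\HH\mid x\text{ has weight }0\}.
\]
We write $W_x=X_x$ for $x\in\B$.

Along any arc in $\HH$ through $0$, the part of the family dominating the arc has
a three-dimensional special fiber inside the integral scheme $C$. Hence the
family is flat near $C$. Fix a $K$-invariant ball $\BB\subset\C^n$ containing
$C\cap\{r\le3\}$. For small $h$, the space $X_h\cap\BB$ is connected, Gorenstein
and log terminal. By averaging over $K$, we extend $\Omega$ to an equivariant
relative volume form $\Omega_h$.

The variety $\B$ is a slice to the orbit of $C$ in the multigraded Hilbert scheme.
Let $\NN=\{x\in\B\mid0\in\overline{G\cdot x}\}$ be its null cone. K-semistable
cones have a good moduli space \cite{Od2}. Luna's fundamental lemma
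\cite[\S4]{AHR}, applied to $[\B/G]$, therefore gives the following.
\begin{itemize}
\item[(L)] For small $x\in\B$, the cone $W_x$ degenerates to $C$ if and only if
$x\in\NN$. Every graded isomorphism $W_x\simeq W_{x'}$ with $x,x'\in\NN$ is induced
by an element of $G$.
\end{itemize}

\subsubsection{Deformations of weight zero}\label{sec:zero}

The singular locus of $C\setminus0$ is a finite union of orbits of $\C\xi$, which
we call \emph{rays}. On the $i$-th ray, choose $p_i$ with $r(p_i)=1$, and let
$K_i\subset K$ be its stabilizer. Near $p_i$, choose a $K_i$-invariant ambient
holomorphic function $w$ with $w(p_i)=0$ and $\xi w=1$. We choose its second jet in
the orbifold chart so that
\[
\kappa:=\log r^2-2\Re w
\]
has no pluriharmonic quadratic part. Then $\kappa$ is a transverse K\"ahler
potential, comparable to the squared distance from the ray on $\{r=1\}$. The
functions $\Re w$ and $\kappa$ extend equivariantly along the ray.

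The slice $C\cap\{w=0\}$ is an ADE singularity $S_0=\C^2/\Gamma$. Let
$S_a\subset\C^3$ be its weighted homogeneous semi-universal deformation, with
volume form $\Omega_S$. If the coordinates on $\C^2$ have weight $1$, then those
on $\C^3$ have weights at least $2$, and the parameters $a$ have even weights at
least $4$. By equivariant versality \cite{Rim}, there are holomorphic
$K_i$-equivariant identifications
\[
X_h\cap\{w=0\}\simeq S_{a_i(h)}\quad\text{near }p_i.
\]
On the minimal resolution of $S_a$, put
$P(a)=-[\Omega_S]\cdot[\overline{\Omega_S}]$. The period map identifies the
parameter space with the quotient of a Cartan subalgebra by the Weyl group, and
$P$ is the squared norm on this subalgebra \cite{Sl, Kr}. Thus $P$ is continuous,
homogeneous of weight $4$, and positive for $a\ne0$.

Embed $(\B,0)$ equivariantly in its Zariski tangent space $V$. Write
$V=V'\oplus V''$ equivariantly, where $V'=\bigcap_i\ker da_i$, and write
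$x=x'+x''$. The deformations in $V'$ are locally trivial on $U=C\setminus0$, so
$V'\subset H^1(U,\mathcal T_U)_0$.

\begin{lem}\label{dim3}
If $C$ is toric, then $V'=0$. In all cases, $G^{\ss}$ acts trivially on $V$.
\end{lem}

\begin{proof}
Suppose that $C$ is toric, defined by the cone over a lattice polygon with
vertices $v_j$. Use the Euler sequence
$0\to\O^{\oplus k}\to\bigoplus_i\O(D_i)\to\mathcal T_U\to0$.
The group $H^2(U,\O)$ has only negative weights. The part of $H^1(U,\O(D_i))$ with
character $m$ is the reduced $H^0$ of the subgraph of the boundary of the polygon
spanned by the vertices with $m(v_j)<-\delta_{ij}$. The vertices with
$m(v_j)\le-1$ span an arc or the whole boundary. Removing $v_i$ disconnects this
set only if $m(v_i)=-1$ and $v_i$ is interior to a proper arc. But then $m$ attains
its maximum at $v_i$, so the arc is not proper. Hence
$H^1(U,\mathcal T_U)_0=0$.

The group $G^{\ss}$ fixes each ray pointwise. It acts non-trivially on the slice
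$\C^2/\Gamma$ only if $\Gamma=\{\pm1\}$, and then there is a single parameter $a$.
So it acts trivially on $V''$.

It remains to treat $V'$ when $G^{\ss}\ne1$ and $C$ is not toric. Then $G$ has rank
two and $\xi$ is rational. The quotient of $U$ is a log del Pezzo pair $(S,D)$ with
standard coefficients and a non-trivial action of $\mathrm{SL}_2$. Such actions on
Hirzebruch surfaces have no fixed points, so the minimal resolution of $S$ is
$\P^2$ or a Hirzebruch surface. The non-toric possibilities are $\P^2$ with a
conic, $\P^1\times\P^1$ with the diagonal, and $\P^1\times\P^1$ with three fibers of
one ruling. In each case,
$H^1(U,\mathcal T_U)_0=H^1(S,\mathcal T_S(-\log D))=0$.
\end{proof}

Let $\varpi_i$ be the weight of $T$ on the $i$-th ray, normalized by
$\varpi_i(\xi)=1$. Decompose $x'=\sum x'_\chi$, where $e^y$ multiplies $x'_\chi$ by
$e^{-\chi(y)}$. On $\NN$, define
\begin{equation}\label{F}
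F(x)=\sum_ib_iP(a_i(x))+\sum_{\chi\ne0}\|x'_\chi\|^2 .
\end{equation}
The constants $b_i>0$ and the Hermitian norms will be fixed in
Lemma \ref{source}. The algorithm does not depend on them. For small $x\in\NN$,
\begin{equation}\label{Fx}
|x|^2+|x''|\lesssim F(x).
\end{equation}

For $y\in N_0$, the element $e^{y-\varpi_i(y)\xi}$ fixes $p_i$ and multiplies
$\Omega_S$ by $e^{-3\varpi_i(y)}$. So $e^y$ multiplies each term of \eqref{F} by
$e^{-\lambda(y)}$, where
\[
\lambda=6\varpi_i\quad\text{or}\quad\lambda=2\chi .
\]
By Lemma \ref{dim3}, each $x\in\NN$ tends to $0$ under a one-parameter subgroup of
$T$. Hence the vectors $\lambda$ of the non-zero terms lie in an open half-space.
If $\dim N_0=2$, then $C$ is toric and $V'=0$. The $\varpi_i$ are then vertices of
the moment polygon, so no three of them are collinear.

\subsubsection{The second step}

Let $\LL=\bigoplus_k\R\ell_k$, ordered by the behaviour as $t\to0$. If $u\in\LL$ is
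positive and its leading term is a multiple of $\ell_k$, put $\lg u=\ell_{k+1}$.
Then $\log u-\lg u$ converges. We say that a function $c(t)$ has \emph{order}
$\gamma\in\LL$ if $\log|c|+\gamma$ converges.

Identify $N_0$ with its dual. Let $\lambda_i\in N_0$ be finitely many distinct
vectors in an open half-space, no three collinear if $\dim N_0=2$. Let
$\gamma_i\ge0$ and $L>0$ be elements of $\LL$. We define $Y\in N_0\otimes\LL$ as
follows. If there are no $\lambda_i$, put $Y=0$. Otherwise put
$\Lambda=\max(\min_i\gamma_i,\lg L)$, start from $Y=0$, and repeat these operations.
\begin{enumerate}
\item[(a)] Put $u_i=\gamma_i+\lambda_i(Y)$ and $u=\min u_i$. Stop if $u=\Lambda$.
\item[(b)] Let $v$ be the point nearest to $0$ in the convex hull of
$\{\lambda_i\mid u_i=u\}$. If $v=\lambda_i$ and $\lambda_j(v)=|v|^2$ for some
$j\ne i$, put $d=\lambda_j-\lambda_i$ and
\[
\delta(\tau)=\tau v+\max\{0,\lg\tau-(u_j-u)\}\,d/|d|^2 .
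\]
Otherwise put $\delta(\tau)=\tau v$.
\item[(c)] Let $\tau_*\in\LL$ be the least positive $\tau$ for which
$u+\tau|v|^2$ equals either $\Lambda$, or $u_k+\lambda_k(\delta(\tau))$ for some $k$
with $\lambda_k(v)<|v|^2$. Replace $Y$ by $Y+\delta(\tau_*)$.
\end{enumerate}
The equations in (c) are linear, since they force $\lg\tau=\lg(u_k-u)$. Unless the
procedure stops, the next value of $|v|$ is strictly smaller. There are finitely
many possible $v$, so the procedure terminates. Also $Y=O(\lg L)$.

\begin{lem}\label{ode}
Let $F_t(y)=\sum c_i(t)e^{-\lambda_i(y)}$, where $c_i(t)>0$ has order $\gamma_i$.
Let $y(s)$ solve $dy/ds=-\nabla F_t(y)$, with an initial value independent of $t$.
Then $y(L)-Y$ converges as $t\to0$.
\end{lem}

\begin{proof}
If the procedure stops at once, each $Lc_i$ converges, and it suffices to rescale
time by $L$. Otherwise, use the time $\tau$ given by $d\tau=F_t\,ds$. Then $y$
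follows the gradient flow of the convex function $\log F_t$. Its velocity is a
convex combination of the $\lambda_i$, so $-\log F_t$ increases at a rate bounded
above and below. Recall that two solutions of a convex gradient flow never move
apart. Consequently, an error term in the equation changes the solution by at
most the integral of its norm.

Suppose that $y-Y$ converges at some time, taken as $\tau=0$, where $Y$ is the
current value in the procedure. Let $Y_*$ be the next value. We show that
$y(\tau_*+\tau)-Y_*$ converges, locally uniformly in $\tau$.

Let $\bar y$ be the flow from $y(0)$ obtained by keeping only the terms with
$\lambda_j(v)=|v|^2$. There are at most two of them. Thus $\bar y$ moves with
velocity $v$, plus a motion orthogonal to $v$. With one term, there is no
orthogonal motion. If $v$ lies strictly between two vectors, the orthogonal motion
tends to an equilibrium. In the remaining case $v=\lambda_i$, the logarithm $q$ of
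the ratio of the $i$-th to the $j$-th term satisfies $q'=|d|^2/(1+e^q)$. So
$e^q+q-|d|^2\tau$ is constant. In every case,
\[
\bar y(\tau_*+\tau)-Y_*\longrightarrow\tau v+\text{const}.
\]

Along $\bar y$ on $[0,\tau_*]$, the discarded terms are
$O(e^{-c\tau}+e^{-c(\tau_*-\tau)})$ relative to $F_t$. Hence $y-\bar y$ is bounded.
Restart $\bar y$ from $y$ at larger and larger fixed times. This shows that all
subsequential limits of $y(\tau_*+\cdot)-Y_*$ are asymptotic, at $-\infty$, to the
same parametrized line. They solve the same convex gradient equation, so they
coincide.

After the last repetition, $e^{-\Lambda}s=e^{-\Lambda}\int d\tau/F_t$ converges to a
function of $\tau-\tau_*$ which increases from $0$ to $\infty$. Since
$e^{-\Lambda}L$ has a positive limit, the lemma follows.
\end{proof}

\subsubsection{The algorithm}\label{sec:alg}

Fix $0\le\arg t\le2\pi$. A \emph{monomial} is a function
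$t^{a_0}\ell_1^{a_1}\cdots\ell_k^{a_k}$. Let $\K$ be the field of germs of the form
(a monomial)$\times$(a convergent power series in finitely many monomials tending
to $0$). Let $\K_0$ be the subfield involving only powers of $t$, and let
$\mathcal R\subset\K$ be the valuation ring of bounded germs. Fix an affine \'etale
neighborhood $\mathcal U$ of $\sigma(0)$, with the induced germ of a section.
An element of $\O(\mathcal U)\otimes\K$ is \emph{pure} if it is a monomial times an
element of $\O(\mathcal U)\otimes\K_0$. The tensor products are over the base.

\begin{defn}
A \emph{chart} is a tuple $z$ of pure generators of $\O(\mathcal U)\otimes\K$,
vanishing on $\sigma$, which are linearly independent on the special fiber $Z$ of
$\operatorname{Spec}\mathcal R[z]$. It is \emph{metric at the scale $r(t)$} if
\begin{itemize}
\item $(\X_t,r^{-2}\omega_t,\sigma(t))$ converges as $t\to0$, and
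\item $z$ converges, near the base point, to an isomorphism of the germ of the
limit space with $(Z,0)$, and this germ is Gorenstein.
\end{itemize}
\end{defn}

Suitable generators of $\O(\mathcal U)$ give a chart which is metric at the scale
$1$. In any chart, the logarithmic parts of the monomials grade the polynomial
ring. They also grade $\O(Z)$. Indeed, in each bounded degree, the ideal of the
family has an echelon basis with respect to a largest minor, and this basis is
pure and bounded. We denote by $\SS$ the torus acting on $Z$ through this grading.

Suppose that $z$ is metric and that $Z$ is singular at $0$. Let $W$ and $C$ be the
cones of $(Z,0)$. We construct a new chart in three steps.

\smallskip
\noindent\emph{Step 1: normal form.}
Embed $C$ by a basis of all homogeneous functions of positive degree up to a large
bound. Identify $W$ with $W_{x_0}$ for some small $x_0\in\NN$. By (L), the torus
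$\SS$ acts on $W$ through $G^0$. Choose the coordinates and the $f_i$ to be
eigenvectors for $\SS\times T$. Lift the coordinates of $W_{x_0}$ to eigenfunctions
on $Z$, and then to pure elements of $\mathcal R[z]$ vanishing on $\sigma$. If the
bound is large, we can make their span contain the old coordinates, so that they
generate the same ring. (Any embedding as in Setup \ref{Setup2} with such
generating lifts may be used.) We call the new coordinates $z$ again.

The germ $(Z,0)$ has equations $f+x_0+(\text{positive weight})$. Lift them to pure
equations $f+h(t)$ of the family. After a constant dilation, $h(t)$ is small. By the
implicit function theorem, an element of $\mathcal G$ tending to the identity moves
$h(t)$ into $\HH$. This operation is holomorphic and $G$-equivariant, so it preserves
purity. We obtain
\[
h(t)=\ell(t)\cdot h^\sharp(t)\in\HH ,
\]
where $h^\sharp$ has coefficients in $\K_0$, and the entries of $\ell(t)\in\SS$ are
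monomials in the $\ell_k$. By connectedness, $X_{h(t)}\cap\BB$ is a neighborhood of
$\sigma(t)$ in $\X_t$.

\smallskip
\noindent\emph{Step 2: the critical weight.}
Let $\gamma_j$ be the orders of the non-zero coefficients of $h(t)$. Let $\chi_j$ be
their weights, so that $e^y$ multiplies them by $e^{-\chi_j(y)}$. Some $\chi_j(\xi)$
is negative. Otherwise, the weights $\xi$ would define a valuation at the smooth
point $\sigma(t)$ with the normalized volume of $C$, which is less than $27$. Put
\[
L=\min_{\chi_j(\xi)<0}\gamma_j/|\chi_j(\xi)|>0 .
\]
Let $x(t)$ consist of the leading monomials, with their coefficients, of those
entries of $h(t)$ with $\chi_j(\xi)=0$ and $\gamma_j=o(L)$. Then $x(t)\to x_0$.

We claim that $x(t)\in\NN$. Let $\ell'(t)$ be the factor of $\ell(t)$ involving the
$\ell_k$ with $\log\ell_k=o(L)$. Then $x(t)=\ell'(t)x^\sharp$ for a constant
$x^\sharp$, and $\ell'(t)^{-1}e^{L\xi/2}h(t)\to x^\sharp$. So $x^\sharp\in\B$. Its
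orbit closure contains $x_0$, which proves the claim.

\smallskip
\noindent\emph{Step 3: the drift.}
Write $F(e^yx(t))=\sum c_i(t)e^{-\lambda_i(y)}$, with distinct $\lambda_i$ and
non-zero $c_i$. Each $c_i$ has an order, which is read off from the leading
monomials of $x'_\chi(t)$ and of the parameters $a(x(t))$. Let $Y$ be the output of
(a)--(c), and put
\[
s_*=\min_{\chi_j(\xi)<0}\frac{\gamma_j+\chi_j(Y)}{|\chi_j(\xi)|}=L+O(\lg L),
\qquad z^+=e^{s_*\xi+Y}z,\qquad r^+=e^{-s_*}r .
\]
In $z^+$, we replace powers of $|t|$ by the same powers of $t$. This is a change by
an element of $K\cap T$.

In the new coordinates, the coefficients of positive weight tend to $0$. So do those
of weight zero, because $F(e^Yx(t))\to0$. The coefficients of negative weight
converge to some $h^+\ne0$. Thus $z^+$ is a chart, and its special fiber
$Z^+=X_{h^+}$ is a negative weight deformation of $C$. In particular, $Z^+$ is
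irreducible, Gorenstein and log terminal.

\subsubsection{Comparison with differential geometric bubbles}

\begin{Thm}\label{comp}
Let $z$ be metric at the scale $r$, with $Z$ singular at $0$.
\begin{enumerate}
\item\label{c1} At all scales $r'$ with $r^+\ll r'\ll r$, the limit is
$(C,\omega_C)$.
\item\label{c2} The chart $z^+$ is metric at the scale $r^+$, and it identifies the
whole limit space with $Z^+$.
\item\label{c3} The tangent cone of $Z^+$ at infinity is $C$. The volume density of
$Z^+$ at $0$ is strictly larger than that of $C$.
\end{enumerate}
\end{Thm}

We prove this in \S\ref{sec:3}.

\begin{proof}[Proof of Theorem \ref{main}]
Start from the chart at the scale $1$, and apply Theorem \ref{comp} as long as the
base point is singular. The process ends by Theorem \ref{review}\eqref{R4}. Below
the last scale the limit is $\C^3$, by smooth convergence. The construction only
uses $(\mathcal U,t,\sigma)$. This proves \eqref{m1}--\eqref{m3}.

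In the first application, $L=a\ell_1$ for some $a>0$. The limit $Z'$ of the family in
the coordinates $t^{-a\xi}z$ is the general fiber of the weighted tangent cone of
$\X$ at the critical weight. This is the description of $\X'_{\min,0}$ in
\cite[\S3]{Od}. The elements $e^{(s_*-L)\xi+Y}$ of $T$ degenerate $Z'$ to $Z_1$ and
$W$ to $C$. Only the signs of finitely many characters matter here, so a
one-parameter subgroup of $T$ has the same limits. This proves \eqref{m4}.
\end{proof}

\section{Proof of the comparison theorem}\label{sec:3}

Throughout this section, $r$ is the radius function of $C$, and we write $r(t)$ for
the scale of the given chart. Implied constants are independent of $t$ and of the
small parameters introduced below.

\subsection{Model potentials}

Let $\rho$ be a $K$-invariant function of degree $0$ on $C$ which equals
$\sqrt\kappa$ near the rays and is positive elsewhere.

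Nearest point projection, for a metric on $\C^3\setminus0$ invariant under $K_i$ and
weighted dilations, embeds $S_0\cap\{\rho^4\gg P(a)\}$ in $S_a$. We pull back the
complex structure and $|\Omega_S|^2$. By homogeneity, they differ from their values
at $a=0$ by relative errors of the form
\begin{equation}\label{exp}
\bigl(\text{a term linear in $a$, of size }O(P\rho^{-4})\bigr)+O(P^{3/2}\rho^{-6}).
\end{equation}
Each derivative costs a factor $\rho^{-1}$. Let $S_a(\rho_1)$ be the compact region
bounded by the image of $\{\rho=\rho_1\}$. The form $\Omega_S$ is exact on its
boundary $S^3/\Gamma$, so Stokes' theorem gives
\begin{equation}\label{deficit}
\int_{S_a(\rho_1)}|\Omega_S|^2=(\text{a boundary integral, smooth in }a)-P(a)
=O(\rho_1^4).
\end{equation}

Use these projections slice by slice near the rays. Away from the rays, use nearest
point projection for a metric on $\C^n\setminus0$ invariant under $K$ and $\xi$, and
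interpolate. We obtain embeddings
\[
\Phi_x\colon C\cap\{\rho^4\gg F(x)\}\longrightarrow W_x .
\]
They are equivariant for $K$ and $\xi$, smooth in $x$, and preserve $w$ near the
rays. Smooth in $x$ means the restriction of a smooth function on $V$.

The derivative of $\Phi_x^*|\Omega_x|^2/|\Omega|^2$ at $x=0$, in a direction
$x'_\chi$ with $\chi\ne0$, is Reeb invariant and smooth in the orbifold sense. It is
orthogonal to all $H_A$, because these are invariant under $K\cap T$. By
Theorem \ref{review}\eqref{R7} and the Fredholm alternative, we can therefore choose
\[
\psi_x=r^2+(\text{a term linear in }x')
\]
so that $(dd^c\psi_x)^3$ and $\Phi_x^*|\Omega_x|^2$ agree to first order in these
directions. Here $d^c$ uses the complex structure of $W_x$, whose contribution is
orthogonal to the $H_A$ for the same reason. The function $\psi_x$ is orbifold smooth,
Reeb invariant, of degree $2$, and equivariant in $x$.

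Near a ray, write $\log\psi_x=2\Re w+c_x+\kappa_x$, where $c_x$ is a constant and
$\kappa_x=\kappa(1+O(|x|))$. Fix a smooth convex increasing function $\mathsf m$,
constant on $[0,2]$ and equal to the identity on $[4,\infty)$. Let $\varepsilon$ be
small, with $\varepsilon^4\ge c_1F(x)$ for a large constant $c_1$. Replace $\kappa_x$
by $\hat\kappa_x=\varepsilon^2\mathsf m(\kappa_x/\varepsilon^2)$. The resulting
potential depends only on $\Re w$ near $\rho=\varepsilon$, so it extends to a function
$\hat\psi_x$ on $W_x$. It is plurisubharmonic by \eqref{exp}.

We treat Reeb invariant orbifold smooth test functions $\phi$ similarly. Let
$\tilde\phi$ equal $\phi$ for $\rho\ge4\varepsilon$, equal the value of $\phi$ on the
ray at the same $\Re w$ for $\rho\le3\varepsilon$, and interpolate by a cutoff. The
two values differ by $O(\rho^2)$. Hence
$\pm dd^c\tilde\phi\lesssim dd^c\hat\psi_x$ on fixed annuli.

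The next lemma computes the obstruction to solving the Monge-Amp\`ere equation on
$W_x$. We write $dF(A)$ for the derivative of $F(e^{sA}x)$ at $s=0$.

\begin{lem}\label{source}
Put $\nu_x=|\Omega_x|^2-(dd^c\hat\psi_x)^3$, for small $x\in\NN$. Then
$\|\nu_x\|_{L^1(r<3)}\lesssim\varepsilon^4|\log\varepsilon|$. The constants and norms
in \eqref{F} can be chosen so that, for $A\in\mathfrak p$ and
$\zeta\in C_c^\infty(0,3)$,
\begin{equation}\label{src}
\int\widetilde{\zeta(r)H_A}\;\nu_x
=dF(A)\int\zeta(r)r^7dr+O(\varepsilon^6|\log\varepsilon|).
\end{equation}
\end{lem}

\begin{proof}
Near a ray, the two terms of $\nu_x$ are constant multiples of
\[
e^{6\Re w}|\mathsf u|^2\,|dw|^2\wedge|\Omega_S|^2
\qquad\text{and}\qquad
\hat\psi_x^3\,|dw|^2\wedge(dd^c\hat\kappa_x)^2 ,
\]
where $\mathsf u$ is a holomorphic unit in $x$ and the coordinates of $\C^3$. Both have
mass $O(\varepsilon^4)$ on $\{\rho\le4\varepsilon\}$. Outside, the density of $\nu_x$ is
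$O(|x|^2+|x''|+P\rho^{-4})$. With \eqref{Fx}, this gives the first assertion.

By homogeneity, the integral in \eqref{src} reduces to an integral transverse to
$\C\xi$, up to $O(\varepsilon^6)$. Away from the rays it is smooth in $x$. On a slice
$S_a(\rho_1)$ with $\rho_1$ fixed, we must integrate $g|\Omega_S|^2$ and
$g(dd^c\hat\kappa_x)^2$. In each case $g=g_0+O(\rho^2)$, with $g_0$ independent of the
point.

The constant $g_0$ contributes a boundary integral, which is smooth in $x$. In the
first case it also contributes $-g_0P(a)$, by \eqref{deficit}. The remainder $g-g_0$
contributes $O(\varepsilon^6)$ on $\{\rho\le4\varepsilon\}$. Outside, \eqref{exp} shows
that its integrand is the value at $a=0$, plus a term linear in $a$ of size
$O(P\rho^{-2})$, plus $O(P^{3/2}\rho^{-4})$. Extending the integrals of the first two
terms to $\rho=0$ costs $O(\varepsilon^6)$ and gives smooth functions of $x$. The last
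term contributes $O(\varepsilon^6|\log\varepsilon|)$.

Since $H_A(p_i)=2\varpi_i(A)$, the coefficient of $\int\zeta r^7dr$ is therefore
\[
-\sum_i6b_i\varpi_i(A)P(a_i(x))+R_A(x)+O(\varepsilon^6|\log\varepsilon|),
\]
with constants $b_i>0$. The function $R_A$ is smooth on $V$, linear in $A$, and
vanishes at $0$. By averaging, we may take it to be $K$-equivariant. On $\NN$, all
$T$-invariant polynomials without constant term vanish. Using \eqref{Fx}, we get
\[
R_A(x)=\sum_{\chi\ne0}q_{A,\chi}(x'_\chi)+O(\varepsilon^6)
\]
with Hermitian forms $q_{A,\chi}$.

It remains to show that $q_{A,\chi}=-2\chi(A)\|\cdot\|^2$ for a positive definite norm.
If $V'$ has a weight $\chi\ne0$, Lemma \ref{dim3} shows that $G^0=T$ has rank two.
As $\chi(\xi)=0$, the vector $\xi$ is rational. The quotient of $U$ is then a
K\"ahler-Einstein Fano orbifold. Its deformations as an orbifold are unobstructed, by
Nakano vanishing. So a non-zero vector of weight $\chi$ is tangent to an equivariant
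disc $b\mapsto x(b)$ in $\B$ on which all $a_i$ vanish. Along this disc no cutoff is
needed, and $\psi_x^3$ defines a smooth metric $e^{-\varphi}$ on the relative
anticanonical bundle of a family of orbifolds.

Consider the Ding functional of the fibers,
\[
\mathcal D(b)=-\log\int e^{-\varphi}-\mathcal E(\varphi),
\]
where $\mathcal E$ is the normalized Monge-Amp\`ere energy, in equivariant
trivializations. Berndtsson's formula \cite[Theorem 1.2]{Ber} expresses the Laplacian
of the first term as a sum of two parts. One is the average of the geodesic curvature
of $\varphi$ against $e^{-\varphi}$. The other is strictly positive when the
Kodaira-Spencer class is non-zero. The proof uses only Hodge theory on the fibers, and
applies to orbifolds. The Laplacian of $\mathcal E$ is the average of the geodesic
curvature against the Monge-Amp\`ere measure. The two averages agree at $b=0$, by the
Einstein equation.

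Since $\mathcal D$ is invariant under rotations, it follows that
$\mathcal D(b)=\mathcal D(0)+c|b|^2+O(|b|^3)$ with $c>0$. Its derivative along $A$ is
$-2c\chi(A)|b|^2+O(|b|^3)$. By the first variation formula, this derivative is also a
fixed positive multiple of $\int_{r<1}H_A\nu_{x(b)}+O(|b|^3)$. This proves the claim.
\end{proof}

We now transfer the model to smooth fibers. Fix a large constant $D$.

\begin{defn}
Let $X=X_h\cap\BB$ be an open subset of some $\X_t$, and let $\omega$ be a rescaling of
$\omega_t$ by a large factor. We say that $(X,\omega)$ is \emph{$\varepsilon$-close} to
$W_x$, for small $x\in\NN$, if $\omega^3=e^\theta|\Omega_h|^2$ and
\[
c_1F(x)\le\varepsilon^4,\qquad|h-x|+\sup|\theta|\le\varepsilon^D .
\]
\end{defn}

Such an $\omega$ has bounded Ricci curvature and is uniformly non-collapsed. Dilations
by factors between $1$ and $\varepsilon^{-1}$ keep $h$ within $\varepsilon^{D/2}$ of
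$x$. So the construction of $\Phi_x$ also gives an embedding $\Phi$ of
$\{\rho>\varepsilon,\ \varepsilon<r<3\}$ into $X$. The structures pulled back by $\Phi$
and $\Phi_x$ differ by $O(\varepsilon^{10})$ in $C^2$.

We transplant $\hat\psi_x$ and the test functions by $\Phi$, and extend them as
functions of $\Re w$ near the rays. Near the vertex, we replace the potential by
$\varepsilon^2\mathsf m(\hat\psi_x/\varepsilon^2)$ and extend it as a constant. This
gives a smooth plurisubharmonic function $\hat\psi$. Put
\[
\hat\omega=dd^c\hat\psi,\qquad\nu=\omega^3-\hat\omega^3,\qquad X(s)=\{\hat\psi<s^2\}.
\]
We call the complement of $\Phi\{\rho>4\varepsilon,\ r>4\varepsilon\}$ the \emph{thin
part}.

The integrals $\int_{X_h\cap\BB}|\Omega_h|^2$ are bounded for small $h$. Indeed, a flat
Gorenstein morphism to a smooth variety, whose fibers have rational singularities,
pushes smooth compactly supported measures to measures with continuous density
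\cite{Re}. Apply this over a resolution of $\HH$, regarded as a real variety, and use
Fatou's lemma. By dilation, the region near the vertex has volume $O(\varepsilon^6)$.
By \eqref{deficit}, the thin part has volume $O(\varepsilon^4)$.

It follows that \emph{both assertions of Lemma \ref{source} hold for $\nu$}. Moreover,
$\hat\omega$ is uniformly equivalent to $\omega_C$ outside the thin part, and
\eqref{exp} gives
\begin{equation}\label{L2}
\|\Phi^*\hat\omega-\omega_C\|_{L^2}+\|\Phi^*(dd^c\tilde\phi)-dd^c\phi\|_{L^2}
\lesssim\varepsilon^2 .
\end{equation}
Finally, let $\Psi$ be a $K$-invariant H\"older extension of $r^2$ to $\C^n$, of degree
$2$ and positive away from $0$. Then $|\hat\psi-\Psi|$ is bounded by a positive power of
$\varepsilon$.

\subsection{Passing to the next scale}

Suppose that $(X,\omega)$ is $\varepsilon$-close to $W_x$. A function $u$ on $X(1)$ is
\emph{admissible} if
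\[
\omega=\hat\omega+dd^cu,\qquad|u|\le1,\qquad|\nabla z|_\omega\le M\qquad\text{on }X(1).
\]
The constant $M$ will be fixed below. Put $E^2=\int_{X(1)}u^2\omega^3$.

Choose a cutoff $\zeta_0(r)$ equal to $1$ for $r\le1/4$ and to $0$ for $r\ge1/2$. Put
$\phi_{A,\tau}=H_Ar^{-8}\zeta_0(r/\tau)$, and define $B_\tau(u)\in\mathfrak p$ by
\[
\langle B_\tau(u),A\rangle=3\int_{\rho>\varepsilon}\Phi^*u\;dd^c\phi_{A,\tau}\wedge\omega_C^2 .
\]
The function $H_Ar^{-8}$ is harmonic, so the integral is over an annulus. By Green's
formula, we can scale the inner product so that the same functional on $C$ sends
$H_B$ to $B$. It annihilates real parts of holomorphic functions, and homogeneous
harmonic functions of degree greater than $2$. We regard $\nabla F$ as an element of
$N_0\subset\mathfrak p$.

\begin{prop}\label{step}
There are small $\mu,\beta>0$ such that the following holds if $M$ is large and then
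$E+\varepsilon$ is small. Let $u$ be admissible, and put
\[
B=B_\mu(u),\qquad g=\mu^{-\xi}e^B,\qquad X^+=X_{gh}\cap\BB,\qquad
\omega^+=\mu^{-2}g_*\omega .
\]
Suppose that $(X^+,\omega^+)$ is $\varepsilon^+$-close to $W_{gx}$, with
$\varepsilon^+$ small, and put $\bar\varepsilon=\max(\varepsilon,\varepsilon^+)$. Then
$|B|\lesssim E$, and there is an admissible $u^+$ on $X^+(1)$ with
\begin{gather}
E^+\le\tfrac12E+O(\bar\varepsilon^{2+\beta}),\label{decay}\\
\bigl|B-B_1(u)+|\log\mu|\,\nabla F\bigr|+|B_1(u^+)|
\lesssim E^2+E\bar\varepsilon^2+\bar\varepsilon^{4+\beta}.\label{drift}
\end{gather}
\end{prop}

\begin{proof}
We write $\varepsilon$ for $\bar\varepsilon$ in error terms, and put
$\delta=E+\varepsilon$.

\smallskip
\noindent\emph{Step 1: a sup bound.}
Since $|\nabla z|\le M$, metric balls of a definite radius about points of $X(0.9)$ lie
in $X(1)$. The potential $\hat\psi+u$ is bounded and has constant Laplacian. It is
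therefore Lipschitz there, by the Cheng-Yau estimate. Thus $u$ is uniformly H\"older
for $\omega$, up to an error bounded by a power of $\varepsilon$. Non-collapsing now
gives $\alpha>0$ such that
\begin{equation}\label{sup}
|u|\lesssim\delta^\alpha\quad\text{on }X(0.9).
\end{equation}

\noindent\emph{Step 2: an energy bound.}
Put $\Theta=\omega^2+\omega\wedge\hat\omega+\hat\omega^2$ and
$\omega'=\omega+2\hat\omega$. Then $\nu=dd^cu\wedge\Theta$ and
$\Theta=3\hat\omega^2+dd^cu\wedge\omega'$. Define
\[
I(s)=\int_{X(s)}(du\wedge d^cu+u^2\hat\omega)\wedge\Theta .
\]
Let $\phi$ be a radial cutoff, modified near the rays as above, so that
$\pm dd^c\phi\lesssim\hat\omega$. Integration by parts gives
\begin{align*}
\int\phi\,du\wedge d^cu\wedge\Theta&=-\int\phi u\nu+\tfrac12\int u^2dd^c\phi\wedge\Theta,\\
\int\phi u^2\hat\omega\wedge\Theta&=3\int\phi u^2\hat\omega^3
+\int\bigl(\tfrac13u^3dd^c\phi-2\phi u\,du\wedge d^cu\bigr)\wedge\hat\omega\wedge\omega' .
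\end{align*}
Hence, for fixed $s<s'\le0.9$,
\[
I(s)\lesssim E^2+\delta^\alpha\varepsilon^4|\log\varepsilon|+\delta^\alpha I(s').
\]
The Chern-Levine-Nirenberg inequality gives $I(0.9)\lesssim1$. Iterate a fixed number of
times and use Young's inequality. For $\beta$ small in terms of $\alpha$, we get
\begin{equation}\label{energy}
I(0.8)\lesssim E^2+\varepsilon^{4+2\beta}.
\end{equation}
Now let $\phi$ be supported in $X(0.8)$, with $\pm dd^c\phi\lesssim\hat\omega$. Another
integration by parts gives
\begin{equation}\label{lin}
\int\phi\nu=3\int u\,dd^c\phi\wedge\hat\omega^2-\int du\wedge d^cu\wedge dd^c\phi\wedge\omega'
=3\int u\,dd^c\phi\wedge\hat\omega^2+O(I(0.8)).
\end{equation}

\noindent\emph{Step 3: the drift.}
Apply \eqref{lin} to the modification of $\phi_{A,1}-\phi_{A,\mu}$. By \eqref{src}, the
left side is $|\log\mu|\,dF(A)+O(\varepsilon^6|\log\varepsilon|)$. By \eqref{L2}, the
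first term on the right is $\langle B_1(u)-B_\mu(u),A\rangle+O(E\varepsilon^2)$. Note
that $\hat\omega^2=0$ outside the image of $\Phi$. This bounds the first term of
\eqref{drift}.

\smallskip
\noindent\emph{Step 4: the new potential.}
Project $\Phi^*u$, in $L^2(r<\mu)$, onto the real parts of holomorphic functions of
degree at most $2$. Represent the result as $\Re p$, with $p$ a polynomial of size
$O(E)$. Define $u^+$ by
\[
\mu^2(\hat\psi^++u^+)\circ g=\hat\psi+u-\Re p .
\]
We claim that, in terms of $\Phi$,
\begin{equation}\label{change}
\mu^2u^+\circ g=u-\Re p|_C-H_B+O(E^2+E\varepsilon^2+\varepsilon^6)
\end{equation}
outside a set of volume $O(\varepsilon^4)$. On that set,
$\mu^2u^+\circ g=u+O(E+\varepsilon^2)$.

Indeed, for $B=0$ and $h=x$, the two models agree away from their cutoffs. The cutoffs
change them by $O(\varepsilon^2)$. The ADE coordinates are holomorphic and
$K_i$-equivariant, so they transform linearly under $e^B$. By \eqref{exp}, the
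derivative in $B$ of the pulled back model thus differs from its value on $C$ by
$O(|x|+P\rho^{-2})=O(\varepsilon^2)$. The same bound holds for $\Phi^*z-z$. This proves
the claim.

Likewise, $\mu^\xi(\Phi^+)^{-1}g\Phi$ differs from the identity by
$O(E+\varepsilon^2+\varepsilon^4\rho^{-4})$ in $C^1$. Inserting \eqref{change} in the
definition of $B_1(u^+)$, and using $B=B_\mu(u)$, we obtain the rest of \eqref{drift}.

\smallskip
\noindent\emph{Step 5: decay.}
If $E\le\varepsilon^{2+\beta}$, then \eqref{decay} follows from \eqref{change}. Otherwise,
consider a sequence with $\delta\to0$ and $E>\varepsilon^{2+\beta}$. By \eqref{sup}, the
thin part contributes $O(\delta^{2\alpha}\varepsilon^4)=o(E^2)$ to the integral of $u^2$
over $X(0.9)$. Outside the thin part, $u/E$ is bounded in $H^1$ by \eqref{energy}. Hardy's
inequality on the exteriors of the tubes and of the ball about the vertex then bounds
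$\int(u/E)^2(\rho^{-2}+r^{-2})$.

So a subsequence of $u/E$ converges strongly in $L^2(r<3/4)$ to a function $\bar u\in H^1$
with $\|\bar u\|_{L^2}\le1$. By \eqref{lin}, $\bar u$ is harmonic on the regular part. The
singular set has zero capacity, so $\bar u$ is harmonic. By Theorem \ref{review}\eqref{R7},
$(\Re p+H_B)/E$ converges to the part of $\bar u$ of degree at most $2$. Let $2+\alpha_0$ be
the next degree of a harmonic function on $C$. Then \eqref{change} gives
$\limsup E^+/E\le c\mu^{\alpha_0}$, with $c$ depending only on $C$. Choosing
$c\mu^{\alpha_0}<1/2$ proves \eqref{decay}.

\smallskip
\noindent\emph{Step 6: admissibility.}
By \eqref{sup}, $|u^+|\le1/10$ on $X^+(2)$. There we also have
$\log|\nabla z|^2\le M'$, where $M'=2\log M+c(\mu)$. The Chern-Lu inequality bounds
$\Delta\log|\nabla z|^2$ from below. Choose $c_0>0$ with $c_0|z|^2\le1/100$ on $\BB$, and
apply the maximum principle on $X^+(2)$ to
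\[
\log|\nabla z|^2-\tfrac14M'(\hat\psi^++u^+-c_0|z|^2).
\]
At an interior maximum, $|\nabla z|$ is bounded independently of $M$. On the boundary, the
expression in parentheses is at least $3.8$. In either case,
$\log|\nabla z|^2\le c+M'/3$ on $X^+(1)$. This is at most $2\log M$ when $M$ is large.
\end{proof}

We also record that admissibility implies
\begin{equation}\label{diam}
\operatorname{diam}_\omega X(0.9)\lesssim1 .
\end{equation}
Indeed, each point of $X(0.9)$ is the center of a ball of definite volume inside $X(1)$.
By the volume bounds near the rays and the vertex, this ball meets the image under $\Phi$
of a fixed connected compact subset of $C^{\rm reg}$. On that set, $\omega$ is uniformly
equivalent to the Euclidean metric, by $|\nabla z|\le M$ and the Monge-Amp\`ere equation.

\subsection{Along the neck}

\begin{proof}[Proof of Theorem \ref{comp}]
We use the coordinates and the notation of \S\ref{sec:alg}.

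\smallskip
\noindent\emph{Step 1: the initial scale.}
Write $r(t)^{-6}\omega_t^3=e^\theta|\Omega_{h(t)}|^2$ near $\sigma(t)$. Up to a bounded
multiple of a local potential, $\theta$ is pluriharmonic. It converges on compact subsets
of $Z^{\rm reg}$. The maximum principle, on curve sections with boundary in the regular
part, bounds it near $\sigma(t)$. So it is uniformly Lipschitz there. Multiplying $r(t)$
by a factor with a positive limit, we may assume that $\theta(\sigma(t))=0$.

Apply Theorem \ref{review}\eqref{R3} to $(Z,0)$. After a graded change of coordinates
tending to the identity, the embeddings of $W$ obtained there lie in $\B$. By (L), they
come from our coordinates by elements of $G$. Composing with isometries, we obtain elements
\[
g_0=k_0e^{s_0\xi+y_0},\qquad k_0\in G^{\ss},\quad y_0\in N_0,
\]
for a sequence $s_0\to\infty$, with $g_0x_0\to0$. The growth statement in
Theorem \ref{review}\eqref{R3} gives $|y_0|+\log\|k_0^{\pm1}\|=o(s_0)$. It also shows that
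the terms of higher order in the lifts tend to $0$. Thus $g_0z$ converges to the given
embedding of $(C,\omega_C)$. Comparing volume forms shows that the corresponding scale on
$Z$ is $e^{-s_0}$.

By Theorem \ref{review}\eqref{R5}, the Cheng-Yau estimate and a diagonal argument, we reach
the following conclusion. For $s_0$ large and then $t$ small, the manifold
$X_{g_0h(t)}\cap\BB$, at the scale $r(t)e^{-s_0}$, has an admissible function with
$E_0+\varepsilon_0$ as small as we wish.

\smallskip
\noindent\emph{Step 2: iteration.}
Apply Proposition \ref{step} repeatedly. We obtain
\[
g_j=k_je^{s_j\xi+y_j},\qquad s_j=s_0+j|\log\mu| .
\]
The function $\theta$ does not change. By \eqref{diam}, it is $O(e^{-s_j})$ on the $j$-th
region. Put
\[
F_j=F(e^{y_j}x(t)),\qquad\eta_j=|g_j(h(t)-x(t))|+e^{-s_j/2},\qquad
\varepsilon_j^4=c_1F_j+\eta_j^{4/D}.
\]
The $j$-th region is $\varepsilon_j$-close to $W_{g_jx(t)}$. Here we use that $G^{\ss}$ fixes
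$x(t)$. Also put
\[
e_j=2^{-j}E_0+\sum_{i\le j+1}2^{i-j}\eta_i^{1/D}.
\]
Since $F_{j+1}=(1+O(E_j))F_j$, the estimates \eqref{decay} and \eqref{drift} give
\begin{equation}\label{flow}
E_j\lesssim F_j^{1/2+\beta/4}+e_j,\qquad
B^{(j)}=-|\log\mu|\,\nabla F+O(F_j^{1+\beta/4}+e_j),
\end{equation}
where $B^{(j)}$ is the correction at the $j$-th step. Its $N_0$-component is
$y_{j+1}-y_j$.

The half-space property gives $|\nabla F|\asymp F$. Therefore
$F_{j+1}\le F_j(1-cF_j+O(e_j))$. As long as $\sum e_j\le1$, it follows that
\[
F_j\lesssim\frac{F_0}{1+jF_0},\qquad\sum_jF_j^{1+\beta/4}\lesssim F_0^{\beta/4}.
\]
So the errors in \eqref{flow} are summable. Hence $k_jk_0^{-1}$ stays bounded. By the
contraction property, $y_j$ stays within a bounded distance of the gradient flow of
$F(e^yx(t))$ starting at $y_0$. In particular, $|y_j|\le o(s_0)+O(\log s_j)$. For
$L/2\le s_j\le2L$, Lemma \ref{ode} gives $|y_j-Y|=o(s_0)$.

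We can now bound $\eta_j$. The coefficients of positive weight contribute $O(e^{-cs_j})$.
Those of weight zero in $h(t)-x(t)$ contribute $O(e^{-cL})$. By the definition of $s_*$,
those of negative weight contribute $O(e^{-c(s_*-s_j)})$, provided that $s_j\le s_*-s_0$.
Hence
\begin{equation}\label{eta}
\eta_j\lesssim e^{-cs_j}+e^{-c(s_*-s_j)} .
\end{equation}
For large $s_0$ this keeps $\sum e_j$, $E_j$ and $\varepsilon_j$ small. By induction, the
iteration continues as long as $s_j\le s_*-s_0$. We now fix $s_0$, and let $J=J(t)$ be the
last index.

\smallskip
\noindent\emph{Step 3: the limit varieties.}
Take a sequence $t\to0$ and indices $j\le J$ with $j\to\infty$. Along a subsequence,
$g_jh(t)$ converges to some $h_\infty$ of negative weight, possibly $0$. We may also assume
that the metrics at the scale $r(t)e^{-s_j}$ converge to a bubble $\mathcal Z$.

For each $p\ge0$, the region $X(0.9)$ of the step $j-p$ contains a ball of radius
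$c\mu^{-p}$ about the base point, and has diameter $O(\mu^{-p})$. Hence $g_jz$ converges
to a proper holomorphic map $\mathcal Z\to X_{h_\infty}$ of polynomial growth. Over compact
subsets of the image of $\Phi$, the metrics are uniformly equivalent to the Euclidean one,
so the map is an isomorphism there. Both varieties are affine and normal, so this proper
birational map is an isomorphism.

If $s_*-s_j\to\infty$, then $h_\infty=0$ and $E_{j-p}\to0$ for every $p$. The limit metric
is then $\omega_C$, which proves \eqref{c1}.

Now take $j=J$. The element $g_Je^{-s_*\xi-Y}$ is bounded, so $z^+$ identifies every
subsequential limit at the scale $r^+$ with $Z^+$. As $t\to0$ we have $F_{J-p}\to0$. By
\eqref{flow} and \eqref{eta}, the upper limits of $E_{J-p}$, $\varepsilon_{J-p}$ and
$|B^{(J-p)}|$ are $O(e^{-cp})$. So the limit
\[
\mathsf g=\lim_{p\to\infty}\lim_{t\to0}k_{J-p}\,e^{y_{J-p}-Y}
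\]
exists along a subsequence. By \eqref{sup}, the limit metric has potentials $\varphi_R$ on
$Z^+\cap\{\Psi<R^2\}$ with
\begin{equation}\label{asymp}
|\varphi_R-\Psi\circ\mathsf g|\lesssim R^{2-c}\qquad(R\to\infty).
\end{equation}
Its volume form is $|\Omega_{h^+}|^2$, and its tangent cone at infinity is $C$.

\smallskip
\noindent\emph{Step 4: the coset $K\mathsf g$ is independent of the sequence.}
For fixed $j$, let $g_j^\infty$ be a subsequential limit of $g_j$ as $t\to0$. At the scale
$e^{-s_j}$ on $Z$, the functions $g_j^\infty z$ converge, as $j\to\infty$, to the given
embedding of $(C,\omega_C)$. So their Gram matrices on the unit ball converge to a fixed
$K$-invariant matrix. The metric on $Z$ does not depend on the sequence, because $z$ is
metric. Therefore, for two sequences, the distance between the cosets $Kg_j^\infty$ tends
to $0$ as $j\to\infty$.

The sum of the errors in \eqref{flow} between the steps $j$ and $J-p$ tends to $0$ as
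$j,p\to\infty$, uniformly for small $t$. Up to this sum, the $G^{\ss}$-component is constant
on that interval, and the $N_0$-component follows the gradient flow. Replacing the length
of the interval by $L$ changes the flow by $o(1)$, since $|\nabla F|\lesssim1/L$ near its
end. Lemma \ref{ode} and the contraction property now show that both sequences give the
same $K\mathsf g$.

\smallskip
\noindent\emph{Step 5: uniqueness of the limit metric.}
The argument is a variant of \cite[Theorem 1.3]{ChS}. Let $\omega$ and $\omega'$ be two
limit metrics on $Z^+$. Put
\[
a(R)=R^{-2}\inf\bigl\{\sup|u|\ \big|\ dd^cu=\omega'-\omega\text{ on }Z^+\cap\{\Psi<R^2\}\bigr\}.
\]
By \eqref{asymp} and Step 4, $a(R)\lesssim R^{-c}$. We claim that there is $\tau\in(0,1)$
such that $a(\tau R)\le\tau^{-c/2}a(R)$ for all large $R$. Iterating this inequality downward
from larger and larger radii gives $a(R)=0$, and hence $\omega=\omega'$.

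To prove the claim, take $R\to\infty$ with $a(R)>0$. Rescale to unit size, and normalize
almost minimizing functions $u$ to have supremum $1$. They satisfy
\[
dd^cu\wedge(\omega^2+\omega\wedge\omega'+\omega'^2)=0 .
\]
Both metrics converge smoothly on $C^{\rm reg}$ to the same cone metric. So a subsequence of
$u$ converges there to a bounded harmonic function. By Theorem \ref{review}\eqref{R7}, we can
subtract the real part of a polynomial so that the limit is $O(r^2)$.

The functions are uniformly bounded, so the convergence also holds in $L^2$. Since
$\omega^3=\omega'^3$, we have $\Delta_\omega u\ge0\ge\Delta_{\omega'}u$. The mean value
inequalities for the two limit metrics then give
$\limsup\sup_{\Psi<\tau^2}|u|\le c'\tau^2$, with $c'$ independent of $\tau$. This proves the
claim for small $\tau$, and completes the proof of \eqref{c2}.

\smallskip
\noindent\emph{Step 6: the density increases.}
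By the Bishop-Gromov theorem, it suffices to show that $Z^+$ is not a metric cone with vertex
$0$. Suppose that it is. Then $Z^+\simeq C$. By Step 3, each $z_i^+$ is a regular function on
$C$, vanishing at the vertex, of growth order $\deg z_i$. The top degree parts of these
functions define an automorphism of $C$, which we may take to be the identity.

It follows that $f+h^+\in\mathcal G^-\cdot f$, where $\mathcal G^-\subset\mathcal G$ is the
unipotent subgroup of negative weight. By the choice of $\mathbb V$, the point $f$ is isolated
in $(\mathcal G^-\cdot f)\cap(f+\mathbb V)$. But this set contains $f+e^{-s\xi}h^+$, which tends
to $f$ as $s\to\infty$. This contradicts $h^+\ne0$, and proves \eqref{c3}.
\end{proof}

\section{Examples via coordinates and weights}\label{sec:ex}

\subsection{The quintic of Example \ref{quintic}}

By Bertini's theorem, the fibers are smooth for small $t\ne0$. The central fiber has a single
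singular point, an isolated $cA_3$ point at the origin. So we are in Setup \ref{Setup}.

The first cone is the toric cone $C_0=\{xy=z^2w^2\}$, a quotient of the conifold. The degrees
of $(x,y,z,w)$ are $(3,3,\frac32,\frac32)$. The weighted tangent cone
$W=\{xy=z^2w^2+z^4\}$ degenerates to $C_0$, so it is the K-semistable cone of the singularity
\cite{LX}. The equation is already in normal form for a monomial choice of $\mathbb V$, and
$L=\frac23\ell_1$.

By the symmetry $x\leftrightarrow y$, the drift is along $A=(0,0,1,-1)$. The term $z^4$ smooths
the $A_1$ singularities along the $z$-axis, and $\lambda(A)=6\cdot\frac23=4$. Hence
$Y=\frac14\ell_2A$. Under $e^{s\xi+Y}$, the coefficients of $z^4$, $w^3$ and $z$ become
\[
\ell_1^{-1},\qquad te^{3s/2}\ell_1^{3/4},\qquad t^3e^{9s/2}\ell_1^{-1/4}.
\]
The second reaches size $1$ first, at $e^{-s}=|t|^{2/3}\ell_1^{1/2}=r_1$. Up to terms containing
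a positive power of $t$, the new equation is
\[
xy=z^2w^2+w^3+\ell_1^{-1}z^4+\ell_1^{-5/2}z .
\]

The next cone is $C_1=\{xy=w^3\}=\C\times\C^2/\mathbb Z_3$, with degrees $(3,3,1,2)$. Replacing
$w$ by $w-z^2/3$ gives the normal form
\[
xy=w^3-\tfrac13z^4w+\tfrac2{27}z^6+\ell_1^{-1}z^4+\ell_1^{-5/2}z .
\]
Now $L=\frac12\ell_2$. The drift is along $A=(-\frac32,-\frac32,1,-1)$, with $\lambda(A)=6$, so
$Y=\frac16\ell_3A$. The coefficients of $z^4$ and $z$ become
\[
e^{2s}\ell_1^{-1}\ell_2^{-7/6},\qquad e^{5s}\ell_1^{-5/2}\ell_2^{-2/3}.
\]
The second reaches size $1$ first, at $e^s=\ell_1^{1/2}\ell_2^{2/15}$. This gives
$Z_2=\{xy=w^3+z\}$ and $r_2=|t|^{2/3}\ell_2^{-2/15}$. The variety $Z_2$ is smooth, so the
algorithm stops.

\subsection{The $A_3$ singularity}

Suppose that the germ of the family is $x^2+y^2+z^2+w^4+tw=0$, with the zero section; compare
\cite[\S5.1]{Sun}. The cone is $\C\times\C^2/\mathbb Z_2$, with degrees $(2,2,2,1)$. The drift is
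$Y=\frac16\ell_2\cdot(-1,-1,-1,1)$, and the coefficient of $w$ becomes $te^{3s}\ell_1^{-1/2}$.
Hence there is exactly one non-conical bubble,
\[
\{x^2+y^2+z^2+w=0\}\simeq\C^3,\qquad\text{at the scale }|t|^{1/3}\ell_1^{-1/6}.
\]
The Milnor fiber $\X'_{\min,0}=\{x^2+y^2+z^2+w^4+w=0\}$ does not occur at any scale.

\begin{thebibliography}{HKKP}

\bibitem[AHR]{AHR} J.~Alper, J.~Hall, D.~Rydh, A Luna \'etale slice theorem for algebraic
stacks, Ann. of Math. 191 (2020).

\bibitem[Ber]{Ber} B.~Berndtsson, Strict and non strict positivity of direct image bundles,
Math. Z. 269 (2011).

\bibitem[BH]{BH} O.~Biquard, H.-J.~Hein, The renormalized volume of a 4-dimensional Ricci-flat
ALE space, J. Differential Geom. 123 (2023).

\bibitem[dBS]{dBS} M.~de Borbon, C.~Spotti, Some models for bubbling of (log) K\"ahler-Einstein
metrics, arXiv:2309.03705.

\bibitem[ChS]{ChS} S.-K.~Chiu, G.~Sz\'ekelyhidi, Higher regularity for singular
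K\"ahler-Einstein metrics, arXiv:2202.11083.

\bibitem[DS1]{DS1} S.~Donaldson, S.~Sun, Gromov-Hausdorff limits of K\"ahler manifolds and
algebraic geometry, Acta Math. 213 (2014).

\bibitem[DS2]{DS2} S.~Donaldson, S.~Sun, Gromov-Hausdorff limits of K\"ahler manifolds and
algebraic geometry, II, J. Differential Geom. 107 (2017).

\bibitem[HKKP]{HKKP} F.~Haiden, L.~Katzarkov, M.~Kontsevich, P.~Pandit, Semistability, modular
lattices, and iterated logarithms, J. Differential Geom. 123 (2023).

\bibitem[HS]{HS} H.-J.~Hein, S.~Sun, Calabi-Yau manifolds with isolated conical singularities,
Publ. Math. IH\'ES 126 (2017).

\bibitem[IN]{IN} A.~Ib\'a\~nez N\'u\~nez, Refined Harder-Narasimhan filtrations in moduli
theory, preprint (2023).

\bibitem[Kr]{Kr} P.~Kronheimer, The construction of ALE spaces as hyper-K\"ahler quotients,
J. Differential Geom. 29 (1989).

\bibitem[LWX]{LWX} C.~Li, X.~Wang, C.~Xu, Algebraicity of the metric tangent cones and
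equivariant K-stability, J. Amer. Math. Soc. 34 (2021).

\bibitem[LX]{LX} C.~Li, C.~Xu, Stability of valuations: higher rational rank, Peking Math. J. 1
(2018).

\bibitem[LS]{LS} G.~Liu, G.~Sz\'ekelyhidi, Gromov-Hausdorff limits of K\"ahler manifolds with
Ricci curvature bounded below II, Comm. Pure Appl. Math. 74 (2021).

\bibitem[MSY]{MSY} D.~Martelli, J.~Sparks, S.-T.~Yau, Sasaki-Einstein manifolds and volume
minimisation, Comm. Math. Phys. 280 (2008).

\bibitem[Od1]{Od} Y.~Odaka, Algebraic geometry of bubbling K\"ahler metrics, arXiv:2406.14518.

\bibitem[Od2]{Od2} Y.~Odaka, Compact moduli of Calabi-Yau cones and Sasaki-Einstein spaces,
arXiv:2405.07939.

\bibitem[Re]{Re} A.~Reiser, Pushforwards of measures on real varieties under maps with rational
singularities, arXiv:1807.00079.

\bibitem[Rim]{Rim} D.~S.~Rim, Equivariant $G$-structure on versal deformations, Trans. Amer.
Math. Soc. 257 (1980).

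\bibitem[RZ]{RZ} X.~Rong, Y.~Zhang, Continuity of extremal transitions and flops for Calabi-Yau
manifolds, J. Differential Geom. 89 (2011).

\bibitem[Sl]{Sl} P.~Slodowy, Simple singularities and simple algebraic groups, Lecture Notes in
Math. 815 (1980).

\bibitem[Sun]{Sun} S.~Sun, Bubbling of K\"ahler-Einstein metrics, arXiv:2303.11309.

\bibitem[SZ]{SZ} S.~Sun, J.~Zhang, No semistability at infinity for Calabi-Yau metrics
asymptotic to cones, Invent. Math. 233 (2023).

\bibitem[Sz]{Sz} G.~Sz\'ekelyhidi, Uniqueness of some Calabi-Yau metrics on $\C^n$, Geom. Funct.
Anal. 30 (2020).

\bibitem[Ta]{Ta} I.~Tazoe, Bubbling limits of non collapsing polarized K3 surfaces, preprint.

\bibitem[XZ]{XZ} C.~Xu, Z.~Zhuang, Boundedness of log Fano cone singularities and discreteness
of local volumes, preprint (2024).

\bibitem[Zh]{Zh} J.~Zhang, On polynomial convergence to tangent cones for singular
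K\"ahler-Einstein metrics, preprint (2024).

\end{thebibliography}

\end{document}
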